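# The triangular vortex lattice is the exact Ginzburg–Landau ground state near the upper critical field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Abrikosov's crystallization conjecture for the full nonlinear Ginzburg–Landau energy on an interval of applied fields. For every $\kappa>1/\sqrt2$ and every field in a fixed upper fraction of the mixed phase, the triangular lattice solution has the least energy per unit area among all configurations on all flat tori, with any number of vortices. It is the only configuration attaining this value, up to symmetries. The energy excess controls the local distance to it, uniformly in the volume. The same holds for the rotating Gross–Pitaevskii gas at small fixed density. The proof uses one computer-assisted result from the literature, the sharp planar Gaussian certificate.

## 1. Introduction

### 1.1 Results

The Ginzburg–Landau energy in an applied field $H$ is
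$$\mathcal G_\Omega(\psi,A)=\int_\Omega|\nabla_A\psi|^2+(\operatorname{curl}A-H)^2+\frac{\kappa^2}{2}(1-|\psi|^2)^2,\qquad\nabla_A=\nabla-iA .$$
Abrikosov [1] predicted that for $\kappa^2>1/2$ and $H$ below $H_{c_2}=\kappa^2$ the ground state is a lattice of vortices. Kleiner, Roth and Autler [11] identified the triangular lattice as the best candidate.

A *configuration* on a flat torus $\mathbb T$ consists of an $H^1$ section and an $H^1$ connection of a Hermitian line bundle of arbitrary degree. We lift configurations to the plane. A *copy* of a planar configuration is its image under a translation, a rotation and a gauge transformation.

**Theorem 1.** *There is an absolute constant $\eta_0>0$ with the following property. Suppose that*
$$\kappa^2>\tfrac12,\qquad \kappa^2-\eta_0\left(\kappa^2-\tfrac12\right)\le H<\kappa^2 .$$
*Then the Ginzburg–Landau equations have a solution $U_\triangle$, periodic up to gauge on a triangular lattice, with one flux quantum and one zero per cell, such that every configuration $U$ on every flat torus $\mathbb T$ satisfies*
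$$\mathcal G_{\mathbb T}(U)\ \ge\ e_\triangle|\mathbb T|+\frac1{C(\kappa,H)}\int_{\mathbb T}\operatorname{dist}_y(U)^2\,dy. \tag{1.1}$$
*Here $e_\triangle$ is the energy per unit area of $U_\triangle$. The quantity $\operatorname{dist}_y(U)$ is the $L^4$ distance from $U$ to the set of copies of $U_\triangle$, on the disc of centre $y$ and radius $\ell$, where $\ell^2$ is the cell area. Moreover, $\mathcal G_{\mathbb T}(U)=e_\triangle|\mathbb T|$ if and only if $U$ is a copy of $U_\triangle$.*

By Bogomolny's bound the vortex-free state is optimal for $H\le1/2$. So Theorem 1 covers a fixed fraction of the mixed phase, uniformly in $\kappa$.

The next result concerns the homogeneous rotating Bose gas studied by Nguyen and Rougerie [14].

**Theorem 2.** *Let $G,\varrho>0$ with $G\varrho\le\eta_0$. The conclusions of Theorem 1, with a constant $C(G,\varrho)$, hold for the Gross–Pitaevskii energy $\frac12\int|\nabla_A\psi|^2+G|\psi|^4$ and its Euler–Lagrange equation, under the constraints $\operatorname{curl}A=2$ and $\int_{\mathbb T}|\psi|^2=\varrho|\mathbb T|$. In particular, the thermodynamic energy $e^{\rm GP}(\varrho)$ of [14] is exactly the energy of the triangular lattice solution, and is real analytic in this range.*

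**Corollary 3.** *Let $\kappa,H$ be as in Theorem 1.*

1. *Every compactly supported change of $U_\triangle$, other than a gauge transformation, strictly raises the energy.*
2. *Let $\Omega$ be smooth, bounded and simply connected. As $L\to\infty$, $\min\mathcal G_{L\Omega}=e_\triangle|L\Omega|+O(L)$. Every minimizer satisfies $\int\operatorname{dist}_y^2\,dy=O(L)$, where $y$ ranges over $L\Omega$ minus a boundary layer of fixed width.*
3. *On a three-dimensional torus $\mathbb T\times S^1$ with vertical applied field $H$, the energy per unit volume is at least $e_\triangle$. Equality holds only for straight vortex lines arranged as in a copy of $U_\triangle$.*

The constant $\eta_0$ comes from a compactness argument and is not explicit. The rest of the mixed phase is not treated here.

### 1.2 Previous results

*Lattice solutions.* Their existence near $H_{c_2}$ is due to Odeh [15]; see also [4, 20]. Among lattices with one vortex per cell, the triangular one minimizes the leading-order energy [2, 12]. Sigal and Tzaneteas [18] proved stability under small finite-energy perturbations with a parity condition, subject to the positivity of two functions of the lattice shape.

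*Limit models.* As $H\to H_{c_2}$, or $\varrho\to0$, the leading term of the energy is given by a quartic problem in the lowest Landau level [3, 9, 14]. For dilute vortices one obtains a Coulomb energy of points [17].

Both limit problems were addressed in 2026. OpenAI [16] constructed the sharp Gaussian certificates conjectured by Cohn and Kumar [6]. From these, Di Fratta and Slastikov [7] and, independently, Cheng [5] deduced that the lowest Landau level constant has the triangular value. Cheng also classified the equality cases and proved stability on each fixed torus. Muratov and Simon [13] announced crystallization and rigidity for the Coulomb energy.

*What is new.* For the Ginzburg–Landau and Gross–Pitaevskii energies themselves, these results give asymptotics and do not identify the ground state. Perturbing them on a fixed torus gives a range of fields that depends on the torus. Indeed, the least Hessian eigenvalue transverse to the symmetries decays at least like the inverse square of the number of vortices [5]. Thus long-wave distortions, or a small density of defects, could have lowered the bulk energy at every $H<H_{c_2}$. Theorems 1 and 2 rule this out. To my knowledge they are the first proofs that a vortex lattice is the bulk ground state of either model at fixed parameters.

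### 1.3 Method

Section 2 writes the lowest Landau level energy density as a square plus a divergence, and proves two Liouville theorems for the vanishing of the square. Section 3 constructs the lattice solution. Section 4 extends the identity to arbitrary sections and magnetic fields, and obtains a coercive inequality that is uniform in the volume.

Section 5 compares the true energy with the limit energy. Their difference has small coefficients, but it is linear in the local distortion of the lattice, whereas the coercivity is quadratic. We show that the linear terms sum to zero up to quadratic errors, even in the presence of dislocations and grain boundaries. They are Noether currents, whose stream functions form an approximate cocycle. Cancellation of linear terms by null Lagrangians is familiar from particle models [13, 19].

### 1.4 Notation

We identify points and vectors of $\mathbb R^2$ with complex numbers, and write $x^\perp=ix$ and $x\wedge y=x^\perp\cdot y$. Discs are denoted $\mathbb D(y,r)$, and means of periodic functions $\langle\cdot\rangle$. Put
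$$\mathcal O=\mathbb Z[e^{i\pi/3}],\quad \Lambda=(2/\sqrt3)^{1/2}\mathcal O,\quad q(k)=\tfrac{\sqrt3}2|k|^2,\quad \beta=\sum_{\nu\in\Lambda}e^{-\pi|\nu|^2}=1.1595\ldots$$
The lattice $\Lambda$ has covolume one. For $U=(u,A)$ put $B=\operatorname{curl}A$ and
$$\mathcal D_A=\partial_1+i\partial_2-i(A_1+iA_2),\qquad \mathcal C(U)=(\mathcal D_Au,\ B-2\pi),\qquad V(u)=\tfrac12|u|^4-\beta|u|^2 .$$
Let $A_0=\pi x^\perp$ and $\mathcal D_0=\mathcal D_{A_0}$. In Sections 2–5, $C$ denotes absolute constants. In particular they never depend on the torus.

## 2. The lowest Landau level

### 2.1 The certificate

**Theorem A** ([16]; [5, Proposition 4.3]). *There are a set $\mathcal N$ of positive integers containing $q(\Lambda\setminus\{0\})$, a constant $a_0>0$ and a real radial Schwartz function $f_1$ on $\mathbb R^2$ with the following property. Each of $e^{-\pi|k|^2}-f_1(k)$ and $\hat f_1(k)$ has the form $e^{-\pi hq(k)}\varphi(q(k))$, with $h=17/50$, where*
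$$\varphi|_{\mathcal N}=0,\qquad\varphi(q)\ge a_0\operatorname{dist}(q,\mathcal N)^2,$$
*and $\varphi$ is bounded with all its derivatives on $[0,\infty)$.*

The function $f_1$ is the minorant of [16] for the Gaussian parameter one. The quadratic lower bound is derived in [5] from the estimates of [16], which are listed in [5] as Hypothesis 4.2.

The derivative bounds follow from the construction in [16, Section 3]. There $f_1$ and $\hat f_1$ are integrals, against finite measures, of the functions $e^{-\pi(h'-i\tau)q}$ and their Fourier transforms, with $h'\in\{17/50,27/50\}$ and $|\tau|\le5/6$. The transforms have exponents $4/(3(h'-i\tau))$, whose real parts exceed $h$.

Theorem A is computer-assisted, its sources are preprints, and I have not repeated the computation. The main results of this paper depend on it.

Let $F=e^{-\pi|k|^2}-f_1+\hat f_1$. Then $F+\hat F=2e^{-\pi|k|^2}$, and Poisson summation gives $F(0)=\beta$. By Theorem A, the square root of $F$ that changes sign at each node is a Schwartz function. Hence
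$$F=\beta\Phi^2,\qquad\Phi(0)=1,$$
where $\Phi$ is real, radial and Schwartz. As a function of $q$, its zeros are simple and form the set $\mathcal N$.

### 2.2 A square plus a divergence

Let $\mathcal F$ be the space of polynomially bounded solutions of $\mathcal D_0v=0$. These are entire functions multiplied by $\varphi_0=e^{-\pi|x|^2/2}$. Let $\Pi$ be the orthogonal projection onto $\ker\mathcal D_0$, extended to polynomially bounded functions by its Gaussian kernel. Then $(\Pi w)(0)=\int\varphi_0w$. The magnetic translations
$$T_kw(x)=e^{i\pi k\wedge x}w(x-k),\qquad T_kT_{k'}=e^{i\pi k\wedge k'}T_{k+k'},$$
commute with $\Pi$. Write $\mathsf X_j=\partial_j+i\pi x_j^\perp$ for the generators of $y\mapsto T_{-y}$.

Let $\theta$ be $\varphi_0$ times the Weierstrass sigma function of $\Lambda$, multiplied by a positive constant so that $\langle|\theta|^2\rangle=1$. It has simple zeros on $\Lambda$ and satisfies
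$$T_\nu\theta=\pm\theta\quad(\nu\in\Lambda),\qquad\theta(e^{i\pi/3}x)=e^{i\pi/3}\theta(x),\qquad\overline{\theta(\bar x)}=\theta(x).$$

The ambiguity function $\Gamma_{v,w}(k)=(v,T_kw)_{L^2}$, antilinear in $v$, is a tempered distribution for $v,w\in\mathcal F$ [8, Chapter 1]. Applying $T_{-y}$ to $v$ and $w$ multiplies it by $e^{2\pi iy\wedge k}$. Moyal's identity
$$\int(v_1,T_kw_1)(v_2,T_{-k}w_2)\,dk=(v_1,w_2)(v_2,w_1)$$
has two consequences, which extend to $\mathcal F$ by continuity. First, taking $v_2=w_2=\varphi_0$ gives
$$\overline{v(y)}w(y)=\int\varphi_0(k)e^{2\pi iy\wedge k}\Gamma_{v,w}(k)\,dk. \tag{2.1}$$
Second, take $w_1=w_2=v$ and let $v_1,v_2$ be magnetic translates of $v$. Then $M(K,k)=\Gamma_{v,v}(K/2+k)\Gamma_{v,v}(K/2-k)$ satisfies
$$M(K,k)=\int e^{2\pi ik\wedge k'}M(K,k')\,dk'. \tag{2.2}$$
The case $K=0$ is the self-duality used in [5, 10].

Define the Hermitian form $n(v,w)=\int\Phi\,\Gamma_{\Pi v,\Pi w}$ and put $n(w)=n(w,w)$. It is rotation invariant. Its integral kernel is a short-time Fourier transform of $\Phi$, so it is Schwartz. By (2.1), $\Gamma_{\theta,\theta}$ is a measure on $\Lambda$ with unit mass at $0$. Therefore $n(T_{-y}\theta)=1$ for all $y$.

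**Lemma 2.1.** *There is a phase-invariant $\mathbb R^2$-valued function $J(w)$, the sum of a quadratic and a quartic form with Schwartz kernels, such that*
$$V(\Pi w(0))+\frac\beta2=\frac\beta2\big(n(w)-1\big)^2+\sum_jJ_j'(w)[\mathsf X_jw]. \tag{2.3}$$

*Proof.* Let $v=\Pi w$. By (2.1), $|v(0)|^4-\beta n(w)^2=\iint\Psi M$, where
$$\Psi(K,k)=e^{-\pi|K|^2/4-\pi|k|^2}-\beta\Phi(K/2+k)\Phi(K/2-k).$$
The function $\Psi(0,k)=e^{-\pi|k|^2}-F(k)$ is radial and changes sign under the Fourier transform. By (2.2), subtracting $e^{-|K|^2}\Psi(0,k)$ from $\Psi$ does not change the integral.

What remains vanishes at $K=0$, so it equals $2\pi i(K_2\Psi_1-K_1\Psi_2)$ with Schwartz functions $\Psi_j$. Since $T_{-y}$ multiplies $M$ by $e^{2\pi iy\wedge K}$, the integral is the divergence at $y=0$ of the vector $(\operatorname{Re}\iint\Psi_jM)_j$ evaluated at $T_{-y}w$. The same division applies to $|v(0)|^2-n(w)=\int(\varphi_0-\Phi)\Gamma_{v,v}$, because $\Phi(0)=1$. ∎

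Averaging (2.3) over the translates of $\theta$ recovers the classical value $\langle|\theta|^4\rangle=\beta$.

### 2.3 Two Liouville theorems

Let $\mathcal T\subset\mathcal F$ be the orbit of $\theta$ under constant phases, magnetic translations and rotations. It has dimension four. The first lemma is a counterpart in the whole plane of Cheng's classification on tori [5], which also uses the Eisenstein norm.

**Lemma 2.2.** *If $v\in\mathcal F$ and $n(T_{-y}v)=1$ for all $y$, then $v\in\mathcal T$.*

*Proof.* The hypothesis says that $\Phi\Gamma=\delta_0$, where $\Gamma=\Gamma_{v,v}$. The function $(e^{2\pi iq}-1)/\Phi$ is smooth and vanishes at $0$, so $e^{2\pi iq}\Gamma=\Gamma$. In particular $q$ is integer-valued on $S=\operatorname{supp}\Gamma$.

Since $q(K/2+k)-q(K/2-k)=\sqrt3K\cdot k$, we get $e^{2\pi i\sqrt3K\cdot k}M=M$. By (2.2), $M$ is therefore invariant under $k\mapsto k\pm\sqrt3K^\perp$. Its support corresponds to $S\times S$. Hence
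$$k_1,k_2\in S\quad\Longrightarrow\quad k_1\pm i\sqrt3\,(k_1+k_2)\in S .$$

Put $z=\frac{\sqrt3}2\bar k_1k_2$. Evaluating $q$ at these two points gives $6\operatorname{Re}z\mp2\sqrt3\operatorname{Im}z\in\mathbb Z$. So $12z\in\mathbb Z[i\sqrt3]\subset\mathcal O$, and its norm is $144\,q(k_1)q(k_2)$. In $\mathcal O$ the prime $2$ is inert and $3$ is ramified. Thus an element with norm divisible by $144$ is divisible by $12$, and $z\in\mathcal O$.

Since $\mathcal O$ is a principal ideal domain, the $\mathcal O$-module generated by $S$ is $k_0\mathcal O$ for some $k_0$. By sesquilinearity, $q(k_0)\in\mathcal O\cap\mathbb R=\mathbb Z$. So $S$ lies in a triangular lattice whose covolume $j$ is a positive integer. This is trivially also true if $S=\{0\}$.

Choose a Schwartz function $\chi\ge0$ with $\chi(0)>0$ and spectrum in $\{q<1\}$. On that disc $\Gamma=\delta_0$, so $\chi*|v|^2$ is constant. By the sub-mean-value inequality, $v$ is bounded. A bounded function with spectrum in a lattice is periodic. Thus $|v|^2$ has mean one and is periodic on a triangular lattice of covolume $1/j$.

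We have $\Delta\log|v|=2\pi\big(\sum_{\rm zeros}\delta-1\big)$, so each cell contains $1/j$ zeros. Hence $j=1$, and $v$ has the same zeros as some element of $\mathcal T$. Their quotient is entire with periodic modulus, so it is constant. The constant has modulus one. ∎

**Lemma 2.3.** *If $w\in\mathcal F$ and $\operatorname{Re}n(T_{-y}\theta,T_{-y}w)=0$ for all $y$, then $w$ is tangent to $\mathcal T$ at $\theta$.*

*Proof.* Let $b=\Gamma_{\theta,w}$ and $b^*=\Gamma_{w,\theta}$, so that $b^*(k)=\overline{b(-k)}$. The hypothesis is $\Phi(b+b^*)=0$. If $T_\nu\theta=\pm\theta$, then
$$b(k+\nu)=\pm e^{-i\pi\nu\wedge k}b(k),\qquad b^*(k+\nu)=\pm e^{i\pi\nu\wedge k}b^*(k).$$
Therefore
$$\Phi(k+\nu)\big(b(k)+e^{2\pi i\nu\wedge k}b^*(k)\big)=0\qquad(\nu\in\Lambda). \tag{2.4}$$

Let $k_0\notin\Lambda$, and let $\nu$ run through the vertices of an elementary triangle containing $-k_0$. Then $q(k_0+\nu)<1$, so $\Phi(k_0+\nu)\ne0$. The three phases $e^{2\pi i\nu\wedge k_0}$ are not all equal, since $k_0\notin\Lambda$. So $b=0$ near $k_0$.

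Near $k=0$, (2.4) with $\nu=0$ gives $b^*=-b$. For $q(\nu)=1$ the zero of $\Phi$ is simple, so (2.4) then gives
$$(2\nu\cdot k+|k|^2)(\nu\wedge k)\,b=0 .$$
Adding the equations for $\nu$ and $-\nu$ yields $\operatorname{Im}(\bar\nu^2k^2)\,b=0$. Varying $\nu$, we find $k^2b=\bar k^2b=0$. So near $0$, $b$ is a combination of $\delta_0,\partial\delta_0,\bar\partial\delta_0,\partial\bar\partial\delta_0$. The condition $b^*=-b$ leaves four real parameters.

These parameters determine $b$ by quasi-periodicity, and hence $w$ by (2.1). The four-dimensional tangent space satisfies the hypothesis, so it is the whole solution space. ∎

## 3. The lattice solution and its copies

### 3.1 The rescaled problem

For $p=(\epsilon,t)$ write $|p|=|\epsilon|+|t|$. In Section 6 we reduce both theorems to the energy
$$E_p(U)=\int_{\mathbb T}\frac1\epsilon|\mathcal D_Au|^2+\frac1{2t\epsilon}\big(B-2\pi+t(|u|^2-\mu)\big)^2+V(u),$$
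with a constant $\mu=\mu(p)$ chosen below. When $t=0$, we omit the middle term and require $B\equiv2\pi$.

Introduce multipliers $\Sigma=(\sigma,m)$, with $\sigma$ a section and $m$ real. For $Z=(U,\Sigma)$ set
$$L_p(Z)=2\Sigma\cdot\mathcal C(U)+W_p(Z),\qquad W_p=V(u)+2tm(|u|^2-\mu)-\epsilon|\sigma|^2-2t\epsilon m^2,$$
where the dot is the real inner product on $\mathbb C\times\mathbb R$. This Lagrangian is regular at $p=0$. For every $\Sigma$,
$$E_p(U)=\int_{\mathbb T}L_p(Z)+\mathcal P,\qquad \mathcal P=\int_{\mathbb T}\frac{|\mathcal D_Au-\epsilon\sigma|^2}\epsilon+\frac{\big(B-2\pi+t(|u|^2-\mu)-2t\epsilon m\big)^2}{2t\epsilon}. \tag{3.1}$$
The Euler–Lagrange equations of $L_p$ are
$$\begin{gathered}\mathcal D_Au=\epsilon\sigma,\qquad B-2\pi+t(|u|^2-\mu)=2t\epsilon m,\\ \mathcal D_A^*\sigma+(|u|^2-\beta+2tm)u=0,\qquad\nabla m=\sigma\bar u.\end{gathered} \tag{3.2}$$

Let $\mathfrak G$ be the group of pairs $(g,\lambda)$, where $gx=e^{i\phi}x+x_0$ and $\lambda\in W^{1,4}_{\rm loc}$ is real, modulo $2\pi$. It acts by
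$$(u,A,\sigma,m)\mapsto\big(e^{i\lambda}u\circ g,\ \ e^{-i\phi}A\circ g+\nabla\lambda,\ \ e^{i(\lambda-\phi)}\sigma\circ g,\ \ m\circ g\big),$$
and on vector fields by pull-back. This action sends $L_p(Z)$ to $L_p(Z)\circ g$.

Call a field *symmetric* if it is fixed by the stabilizer of $c_*=(\theta,A_0)$. That stabilizer consists of the lattice translations and six-fold rotations, each with a unique gauge factor. The Lagrangian is also invariant under the reflection
$$(u,A,\sigma,m)(x)\mapsto(\bar u,-\bar A,\bar\sigma,m)(\bar x).$$

**Lemma 3.1.** *For small $p$ there is a symmetric, reflection-invariant solution $Z_p=(U_p,\Sigma_p)$ of (3.2), with $\mu=\langle|u|^2-2\epsilon m\rangle$, such that*
$$\big\langle\operatorname{Re}(\bar\sigma\,\mathcal D_0u)+m(B+2\pi)\big\rangle=0. \tag{3.3}$$
*It depends analytically on $p$ with values in $H^{12}$ of a cell, and $U_0=c_*$.*

Condition (3.3) says that the pressure vanishes. At $p=0$ it reads $\langle m_0\rangle=0$.

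*Proof.* Work with symmetric, reflection-invariant fields, and write $A=A_0+a$ with $\operatorname{div}a=0$. Symmetric vector fields have mean zero. The first and third equations in (3.2) show that
$$(\partial_1-i\partial_2)(\sigma\bar u)=-(\mathcal D_A^*\sigma)\bar u+\sigma\overline{\mathcal D_Au}$$
is real, so that $\sigma\bar u$ is a periodic gradient. We may therefore replace the fourth equation by $\Delta m=\operatorname{div}(\sigma\bar u)$. By the choice of $\mu$, the mean of the second equation holds automatically.

In this class of fields, $\mathcal D_0$ is onto with kernel $\mathbb R\theta$, and $\mathcal D_0^*$ is injective with range $\theta^\perp$. Since $\langle|\theta|^4\rangle=\beta$, there is a solution at $p=0$ with $U=c_*$.

The linearization at this solution is triangular.

- The second equation determines $\dot a$.
- The first determines $\dot u$ up to a real multiple of $\theta$.
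- The third determines that multiple and $\dot\sigma$, since $\langle(3|\theta|^2-\beta)|\theta|^2\rangle=2\beta\ne0$.
- The fourth and (3.3) determine $\dot m$.

The analytic implicit function theorem applies. ∎

Let $\bar e_p=\langle L_p(Z_p)\rangle$. By (3.1) this is the energy per unit area of $U_p$. Also $\bar e_0=-\beta/2$.

A *crystal* is an element $c=(\theta^c,A^c)$ of the orbit $\mathfrak Gc_*$. If $c=\mathsf gc_*$ and $Y$ is symmetric, then $Y^c=\mathsf gY$ is well defined. Thus the $U_p^c$ are the copies of $U_p$, and $U_0^c=c$. Set
$$d_p(U;y,r)=\min_c\|U-U_p^c\|_{L^4(\mathbb D(y,r))}.$$
The minimum is attained, because motions modulo the stabilizer form a compact set and the gauge functions of a minimizing sequence are bounded in $W^{1,4}$ of the disc.

Our main estimate is the following.

**Theorem 3.2.** *There are absolute constants $\eta_1,C>0$ such that, for $0<\epsilon\le\eta_1$, $0\le t\le\eta_1$ and every configuration on every flat torus,*
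$$E_p(U)\ge\bar e_p|\mathbb T|+C^{-1}\int_{\mathbb T}d_p(U;y,1)^2\,dy .$$
*If $E_p(U)=\bar e_p|\mathbb T|$, then $U$ is a copy of $U_p$.*

### 3.2 Comparing crystals

Let $c$ be a crystal, $\lambda$ a real function, and $\xi$ a Killing field with time-one flow $g$. Write $[\xi,\lambda]c$ for the image of $c$ under
$$\Big(g,\ \lambda(x)-\int_{[x,gx]}A^c\Big)\in\mathfrak G .$$
If $c'=[\xi,\lambda]c$ and $\phi$ is the rotation angle of $g$, Stokes' theorem gives
$$A^{c'}=A^c+\nabla\lambda+i\pi(1+e^{-i\phi})(gx-x). \tag{3.4}$$
For $\mathfrak t=(\xi,\lambda)$, let $\mathfrak tY^c$ be the derivative of $Y^{[\tau\xi,\tau\lambda]c}$ at $\tau=0$. For instance, $\mathfrak tu^c=\xi\cdot\nabla_{A^c}u^c+i\lambda u^c$ and $\mathfrak tA^c=2\pi\xi^\perp+\nabla\lambda$. On scalars and vector fields, $\mathfrak t$ is the Lie derivative along $\xi$.

**Lemma 3.3.** *Let $p$ be small, let $\mathbb D$ be a disc of radius between $1$ and $4$, and put $\eta=\|U_p^{c'}-U_p^c\|_{L^4(\mathbb D)}$. Then $c'=[\xi,\lambda]c$ with*
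$$\|\xi\|_{C^1(\mathbb D)}\le C\min(1,\eta),\qquad\|\lambda\|_{L^\infty(\mathbb D)}+\|\nabla\lambda\|_{L^4(\mathbb D)}\le C\eta .$$
*On $\mathbb D$, every symmetric section, scalar or vector field $Y$ satisfies*
$$|Y^{c'}-Y^c|\le C\|Y\|_{C^1}\min(1,\eta),\qquad|Y^{c'}-Y^c-\mathfrak tY^c|\le C\|Y\|_{C^2}\eta^2, \tag{3.5}$$
*with norms taken on a cell. Also $|A^{c'}-A^c-\mathfrak tA^c|\le C\eta^2$.*

*Proof.* The function $|\theta|^2$ is real analytic with zero set $\Lambda$. So $g\mapsto|\theta|^2\circ g$ embeds the compact manifold of motions modulo lattice symmetries into $L^2(\mathbb D)$. This embedding is bi-Lipschitz, and remains so when $\theta$ is replaced by $u_p$. Comparing densities therefore produces $\xi$.

Now $c'$ and $[\xi,0]c$ differ by a gauge transformation $\lambda$. By (3.4),
$$\|\nabla\lambda\|_{L^4(\mathbb D)}+\|(e^{i\lambda}-1)u_p^{c'}\|_{L^4(\mathbb D)}\le C\eta .$$
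By Morrey's inequality, $\lambda$ is within $C\eta$ of a constant in $2\pi\mathbb Z$, which we subtract. The remaining bounds follow from Taylor's formula and (3.4). ∎

From now on put
$$d(y)=d_0(U;y,4),\qquad\delta(y)^2=\int_{\mathbb R^2}\frac{d(x)^2\,dx}{(1+|x-y|)^3},\qquad\|w\|_{y,N}=\sup_{r\ge1}r^{-N}\|w\|_{L^4(\mathbb D(y,r))}.$$

**Lemma 3.4.** *There is an absolute exponent $N$ such that, for all $U$ and $y$, some crystal $c$ satisfies $\|U-c\|_{y,N}\le C\delta(y)$.*

*Proof.* Take $y=0$. Call a quantity attached to $j\in\mathbb Z^2$ *controlled* if it is at most $C(1+|j|)^C\delta(0)$. For each $j$ there is a crystal $c_j$ with $\|U-c_j\|_{L^4(\mathbb D(j,3))}$ controlled.

Apply Lemma 3.3 along a shortest lattice path from $0$ to $j$. Displacements are subadditive under composition of isometries. So, up to gauge, $c_j$ is the image of $c_0$ under a motion whose displacement on $\mathbb D(j,3)$ is controlled. By (3.4), we may replace $c_j$ by a gauge transform of $c_0$, say by $\lambda_j$, while keeping $U-c_j$ controlled.

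For neighbours $j,j'$, the argument of Lemma 3.3 shows that $\lambda_j-\lambda_{j'}$ is controlled in $W^{1,4}(\mathbb D(j,2))$ modulo $2\pi\mathbb Z$. Add multiples of $2\pi$ so that it is itself controlled on the horizontal axis and on all vertical edges. Going around unit squares, starting from the axis, controls it on all horizontal edges as well, since the errors only add.

Glue the $\lambda_j$ with a partition of unity. The resulting gauge transform of $c_0$ is the required crystal. ∎

## 4. Coercivity at $p=0$

In this section $U$ is a smooth configuration, with arbitrary magnetic field.

### 4.1 The identity in a variable field

For a section $u$, let
$$u_y(x)=u(y+x)\exp\Big(-i\int_{[y,y+x]}A\Big).$$
When $A=A_0$ this is $T_{-y}u$. Put $v(y)=(\Pi u_y)(0)$, $n(y)=n(u_y)$ and $J(y)=J(u_y)$. For a pair $\zeta=(\zeta_1,\zeta_2)$ consisting of a section and a real function, put
$$b_1=\int_0^1\tau\,\zeta_2(y+\tau x)\,d\tau,\qquad b_2=\int_0^1(1-\tau)\,\zeta_2(y+\tau x)\,d\tau .$$
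With $\zeta=\mathcal C(U)$, differentiating the line integral gives
$$\mathcal D_0u_y=(\zeta_1)_y-xb_1u_y,\qquad(\partial_{y_j}-iA_j(y))u_y=\mathsf X_ju_y+ix_j^\perp b_2u_y .$$
The Cauchy–Pompeiu formula reads $w(0)-\Pi w(0)=-\frac1{2\pi}\int x^{-1}\varphi_0\,\mathcal D_0w$. Hence $u(y)-v(y)=\mathsf w_y(U)[\mathcal C(U)]$, where
$$\mathsf w_y(U)[\zeta]=-\frac1{2\pi}\int\varphi_0(x)\Big(\frac{(\zeta_1)_y(x)}x-b_1u_y(x)\Big)dx .$$
Also $V(u)-V(v)=\operatorname{Re}\bar P(u-v)$, with $P=\big(\tfrac12|u|^2+\tfrac12|v|^2-\beta\big)(u+v)$. Applying (2.3) to $u_y$ and using the phase invariance of $J$, we obtain the exact identity
$$V(u)+\frac\beta2=\frac\beta2(n-1)^2+\operatorname{div}J+\mathsf r(U)[\mathcal C(U)]. \tag{4.1}$$
The remainder is real-linear in $\zeta$:
$$\mathsf r_y(U)[\zeta]=\operatorname{Re}\big(\overline{P(y)}\,\mathsf w_y(U)[\zeta]\big)-\sum_jJ_j'(u_y)[ix_j^\perp b_2u_y].$$

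### 4.2 Large values of $u$

For $\ell_0\ge1$ define
$$\omega(x)=\frac1{\pi\ell_0^2}\Big(1+\frac{|x|^2}{\ell_0^2}\Big)^{-2},\qquad f=\omega*|u|^4,\qquad\mathcal L=\{f>8\},\qquad\gamma=1-\omega*1_{\mathcal L}.$$
Then $\int\omega=1$ and $|\nabla\omega|\le2\omega/\ell_0$. Since $J$ has Schwartz kernels, $\omega*|J|\le C(1+f)$, with $C$ independent of $\ell_0$.

Let $\Theta=\min(1,8/f)$, so that $|\nabla\Theta|\le2/\ell_0$. Consider
$$\omega*\big(V(u)+\tfrac\beta2\big)-\operatorname{div}(\Theta\,\omega*J).$$
We have $V(u)+\beta/2\ge|u|^4/4-1$. So on $\mathcal L$ this expression is at least $f/8-Cf/\ell_0$. Fix $\ell_0$ so that this is at least $f/16$. Outside $\mathcal L$ we have $\Theta=1$ and can use (4.1). Integration gives
$$\int_{\mathbb T}\Big(V(u)+\frac\beta2\Big)\ge\frac1{16}\int_{\mathcal L}f+\frac\beta2\int_{\mathbb T}\gamma(n-1)^2+\int_{\mathbb T}\gamma\,\mathsf r(U)[\mathcal C(U)]. \tag{4.2}$$

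At distance $r$ from the complement of $\mathcal L$, we have $f\le C(1+r)^4$ and $\gamma\le C(1+r)^{-2}$. Therefore
$$\gamma(1+f)\le C\big(1+f^{1/2}1_{\mathcal L}\big). \tag{4.3}$$
Each of $f$, $\gamma$ and $1-\gamma$ varies by at most a constant factor on unit discs.

### 4.3 The remainder

**Lemma 4.1.** *Let $\zeta$ be supported in $\mathbb D(x_0,1)$, let $c$ be a crystal, and put*
$$I=\frac{1+f(y_0)}{(1+|x_0-y_0|)^{3}}\,\|\zeta\|_2 .$$
*Then*
$$\int_{\mathbb D(y_0,1)}|\mathsf r(U)[\zeta]|\le CI,\qquad\int_{\mathbb D(y_0,1)}\big|\mathsf r(U)[\zeta]-\mathsf r(c)[\zeta]\big|\le CI\min\big(1,\|U-c\|_{x_0,N}\big).$$

*Proof.* Norms in $y$ are taken on $\mathbb D(y_0,1)$. Only $|x|\ge|x_0-y_0|-2$ contributes to the integrals containing $\zeta$. Their kernels decay rapidly, so each bound below comes with any negative power of $1+|x_0-y_0|$. We suppress this factor.

Put $\rho=(1+f(y_0))^{1/4}$. Then $\|u_y\|_{0,1}\le C\rho$ and $\|P\|_{L^{4/3}}\le C\rho^3$. Next,
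$$\|\mathsf w(U)[\zeta]\|_{L^4}\le C\rho\|\zeta\|_2 .$$
For the $\zeta_1$ term this is Young's inequality, since $\varphi_0/x\in L^{4/3}$. For the $\zeta_2$ term, use $\|b_1\|_{L^2(dx)}\le\|\zeta_2\|_2$.

The functional $J'(u_y)$ has a kernel bounded by $\rho^3$ times a rapidly decreasing function of $x$. Cauchy–Schwarz in $y$, at fixed $x$ and $\tau$, bounds the last term of $\mathsf r$ in $L^1$ by $C\rho^4\|\zeta\|_2$. This proves the first estimate. The same estimate holds for $c$ with $\rho=1$.

Now let $\eta=\|U-c\|_{y_0,N}$. By Minkowski's inequality, the phase $\int_{[y,y+x]}(A-A^c)$ has norm at most

- $Cr^{N+1}\eta$ in $L^4(\{|x|<r\})$, for fixed $y$ and $r\ge1$;
- $C(1+|x|)^{N+1}\eta$ in $L^4(dy)$, for fixed $x$.

Since $\theta^c$ is bounded, $u_y(x)-\theta^c_y(x)$ obeys the same two bounds. Hence $\|P(U)-P(c)\|_{L^{4/3}}\le C\rho^2\eta$. Likewise, the kernels of $J'(u_y)$ and $J'(\theta^c_y)$ differ by at most $\rho^2\eta$ times a rapidly decreasing function. Cauchy–Schwarz in $y$ gives $\|\mathsf w(U)[\zeta]-\mathsf w(c)[\zeta]\|_{L^1}\le C\eta\|\zeta\|_2$, and $P(c)$ is bounded.

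Replacing one factor at a time bounds the difference by $C\rho^4\eta\|\zeta\|_2$. Finally, $\eta\le(1+|x_0-y_0|)^N\|U-c\|_{x_0,N}$. ∎

**Lemma 4.2.** *For a crystal $c$ and compactly supported $\zeta\in L^2$,*
$$\int_{\mathbb R^2}\mathsf r_y(c)[\zeta]\,dy=-2\int_{\mathbb R^2}\Sigma_0^c\cdot\zeta .$$

*Proof.* We may take $c$ smooth. By Lemma 4.1 and covariance under translations and gauge transformations, the formula holds with some gauge-periodic $\tilde\Sigma=(\tilde\sigma,\tilde m)\in L^2_{\rm loc}$ in place of $\Sigma_0^c$.

Let $U_\tau$ be a smooth curve through $c$ of configurations with the same periods. Average (4.1) and differentiate at $\tau=0$. Since $n-1=O(\tau)$ and $\mathcal C(c)=0$,
$$\partial_\tau\langle V(u_\tau)\rangle=-2\langle\tilde\Sigma\cdot\partial_\tau\mathcal C(U_\tau)\rangle .$$
By (3.2), $\Sigma_0^c$ satisfies the same relation. The derivatives $\partial_\tau\mathcal C(U_\tau)$ range over all smooth gauge-periodic $\zeta$ with $\langle\zeta_2\rangle=0$. So $\tilde\sigma=\sigma_0^c$, and $\tilde m-m_0^c$ is constant.

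Now take for $U_\tau$ the pull-back of $c$ under $x\mapsto(1+\tau)x$. Then $\langle V\rangle$ is constant and $\partial_\tau\mathcal C=(0,4\pi)$. The same differentiation gives $\langle\tilde m\rangle=0=\langle m_0^c\rangle$. ∎

### 4.4 The square controls the distance

**Lemma 4.3.** *We have*
$$\int_{\mathbb T}d^2\le C\int_{\mathbb T}\Big(\min\big(1,(n-1)^2\big)+|\mathcal C(U)|^2+f1_{\mathcal L}\Big).$$

*Proof.* Put
$$Q(y)=f1_{\mathcal L}(y)+\int_{\mathbb R^2}\frac{\min(1,(n-1)^2)+|\mathcal C(U)|^2}{(1+|x-y|)^3}\,dx .$$
Since $\int_{\mathbb T}\delta^2\le C\int_{\mathbb T}d^2$, it suffices to show that for each $\eta>0$ there is $C_\eta$ with
$$d(y)^2\le\eta\,\delta(y)^2+C_\eta Q(y).$$

Suppose instead that $d_j^2>\eta\delta_j^2+jQ_j$ for configurations $U_j$ and points $y_j$. A Coulomb gauge on $\mathbb D(y,4)$ shows that $d^2\le C(1+Q)$. So $d_j$ is bounded, and we may assume that $d_j\to d_\infty$. Also $Q_j=o(d_j^2)$.

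Apply Lemma 3.4, and then an element of $\mathfrak G$. We may assume that $y_j$ is bounded and that
$$U_j=(\theta+d_jw_j,\ A_0+d_ja_j),\qquad\sup_j\|(w_j,a_j)\|_{0,N}<\infty .$$

We have $\operatorname{curl}a_j\to0$ in $L^2_{\rm loc}$. On discs $\mathbb D(0,r_j)$ with $r_j\to\infty$ slowly enough, the Hodge decomposition gives $a_j=\nabla\lambda_j+o_{L^4}(1)$, with $\lambda_j(0)=0$. Cut $\lambda_j$ off at scale $r_j$ and apply the gauge transformation $-d_j\lambda_j$. After this, $a_j\to0$ in $L^4_{\rm loc}$. By Morrey's inequality, $(w_j,a_j)$ remains bounded in $\|\cdot\|_{0,N+1}$.

Now
$$\mathcal D_0w_j=d_j^{-1}\mathcal D_{A_j}u_j+ia_ju_j\to0\quad\text{in }L^2_{\rm loc}.$$
By interior elliptic estimates and Rellich's theorem, a subsequence of $w_j$ converges in $L^4_{\rm loc}$ to some $w\in\mathcal F$.

For each $y$, the functions $d_j^{-1}\big((u_j)_y-T_{-y}\theta\big)$ converge to $T_{-y}w$ in $L^4_{\rm loc}$, with uniform polynomial bounds. The form $n$ has a Schwartz kernel, so
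$$d_j^{-1}(n_j(y)-1)\to2\operatorname{Re}n(T_{-y}\theta,T_{-y}w)+d_\infty n(T_{-y}w).$$
This limit vanishes identically, by Fatou's lemma and $Q_j=o(d_j^2)$.

If $d_\infty>0$, Lemma 2.2 gives $\theta+d_\infty w\in\mathcal T$, which forces $d_j\to0$. If $d_\infty=0$, Lemma 2.3 shows that $w$ is tangent to $\mathcal T$, which forces $d_j=o(d_j)$. Both are contradictions. ∎

### 4.5 The inequality

Passing to a finite cover, we assume from now on that the shortest period of $\mathbb T$ exceeds $100$. Choose a maximal $\frac12$-separated set $\{x_i\}\subset\mathbb T$. Let $\{\chi_i\}$ be a smooth partition of unity subordinate to the discs $\mathbb D_i=\mathbb D(x_i,1)$, with $|\nabla\chi_i|\le C$. A crystal attached to $i$ is chosen on one lift of $\mathbb D_i$ and carried to the other lifts by gauge periodicity.

**Proposition 4.4.** *Let $U$ be a configuration, let $c_i$ be arbitrary crystals, and put*
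$$\Sigma=\sum_i\chi_i\Sigma_0^{c_i},\qquad\eta^2=\sum_i\|U-c_i\|_{L^4(\mathbb D_i)}^2 .$$
*Then*
$$\int_{\mathbb T}\big(L_0(U,\Sigma)-\bar e_0\big)\ge C^{-1}\int_{\mathbb T}\big(d^2+(f-8)_+\big)-C\|\mathcal C(U)\|_2^2-C\eta\|\mathcal C(U)\|_2 .$$

*Proof.* By density we may take $U$ smooth. Put $\zeta_i=\chi_i\mathcal C(U)$. The last term of (4.2) equals $\sum_i\int_{\mathbb R^2}\gamma\,\mathsf r(U)[\zeta_i]$.

Let $\tilde c_i$ be the crystal given by Lemma 3.4 at $x_i$. Lemmas 4.1 and 4.2, together with (4.3), give
$$\Big|\int\gamma\,\mathsf r(U)[\zeta_i]+2\int\Sigma_0^{\tilde c_i}\cdot\zeta_i\Big|\le C\|\zeta_i\|_2\Big(\delta(x_i)+\int\frac{f^{1/2}1_{\mathcal L}+1-\gamma}{(1+|y-x_i|)^3}\,dy\Big).$$
By (3.5), $|\Sigma_0^{\tilde c_i}-\Sigma_0^{c_i}|\le C\big(\delta(x_i)+\|U-c_i\|_{L^4(\mathbb D_i)}\big)$ on $\mathbb D_i$.

Put $\mathfrak E=\int_{\mathbb T}d^2+\int_{\mathcal L}f$, and note that $\int_{\mathbb T}(1-\gamma)=|\mathcal L|$. Summing over $i$ with Cauchy–Schwarz, we get
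$$\int_{\mathbb T}\big(L_0(U,\Sigma)-\bar e_0\big)\ge\frac1{16}\int_{\mathcal L}f+\frac\beta2\int_{\mathbb T}\gamma(n-1)^2-C\|\mathcal C(U)\|_2\big(\mathfrak E^{1/2}+\eta\big).$$
We have $\min(1,(n-1)^2)\le\gamma(n-1)^2+1-\gamma$. So by Lemma 4.3, the first two terms on the right add up to at least $C^{-1}\mathfrak E-C\|\mathcal C(U)\|_2^2$. Young's inequality completes the proof. ∎

## 5. Proof of Theorem 3.2

### 5.1 Noether currents

Let $Z^*$ be a copy of $Z_p$, and let $Z=Z^*+h$ with $h=(h_u,h_A,h_\Sigma)$. Expanding $L_p$ and using (3.2) gives
$$L_p(Z)=L_p(Z^*)+\operatorname{div}\alpha(Z^*,h)+\mathcal R_p(Z^*,h), \tag{5.1}$$
where
$$\alpha(Z^*,h)=2\sigma^*\bar h_u-2im^*h_A$$
and
$$\mathcal R_p(Z^*,h)=2h_\Sigma\cdot\big(\mathcal C(U)-\mathcal C(U^*)\big)+2\operatorname{Re}(-i\bar\sigma^*h_Ah_u)+W_p(Z)-W_p(Z^*)-W_p'(Z^*)h .$$
Let $Y_p=\nabla\Delta^{-1}(L_p(Z_p)-\bar e_p)$. This is a symmetric vector field, and $L_p(Z_p)=\bar e_p+\operatorname{div}Y_p$.

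**Lemma 5.1.** *There are a symmetric vector field $\mathbf s_p$ and a symmetric scalar $s_p$, both analytic in $p$ with values in $C^2$, such that for every crystal $c$ and every $\mathfrak t=(\xi,\lambda)$,*
$$\mathfrak tY_p^c-\alpha(Z_p^c,\mathfrak tZ_p^c)=\nabla^\perp\big(2m_p^c\lambda+\mathbf s_p^c\cdot\xi+s_p^c\operatorname{curl}\xi\big).$$

*Proof.* By covariance we may take $c=c_*$. The left side is divergence-free: by (5.1) and the invariance of $L_p$, both of its terms have divergence $\xi\cdot\nabla L_p(Z_p)$.

For $\xi=0$ it equals $2i\lambda\sigma\bar u+2im\nabla\lambda$. By (3.2) this is $\nabla^\perp(2m\lambda)$.

For $\lambda=0$ it has the form $\mathsf T(x)\xi(x)+\mathsf t(x)\operatorname{curl}\xi$, with a periodic matrix $\mathsf T$ and a periodic vector $\mathsf t$. Both are equivariant under the lattice rotations. The mean of $\mathsf T$ also commutes with the reflection, so it is a multiple of the identity. Direct calculation gives
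$$\operatorname{tr}\mathsf T=\operatorname{div}Y_p-2\operatorname{Re}(\bar\sigma\,\mathcal D_0u)-2m(B+2\pi).$$
By (3.3), $\langle\mathsf T\rangle=0$.

For constant $\xi$ we can therefore write $\mathsf T\xi=\nabla^\perp(\mathbf s_p\cdot\xi)$, with a unique periodic $\mathbf s_p$ of mean zero. Uniqueness makes $\mathbf s_p$ symmetric.

For general $\xi$, subtracting $\nabla^\perp(\mathbf s_p\cdot\xi)$ leaves the constant $\operatorname{curl}\xi$ times a symmetric divergence-free vector field. This field has mean zero, so it equals $\nabla^\perp s_p$ for a symmetric scalar $s_p$ of mean zero. ∎

### 5.2 Moving the configuration

Given $U$, choose crystals $c_i$ attaining $d_i=d_p(U;x_i,3)$. We write a superscript $i$ for $c_i$. Define
$$\Sigma=\sum_i\chi_i\Sigma_p^i,\qquad Z=(U,\Sigma),\qquad R^i=Z_0^i-Z_p^i,\qquad R=\sum_i\chi_iR^i,\qquad Z'=Z+R .$$
Then $Z'=(U',\sum_i\chi_i\Sigma_0^i)$, where $U'$ is a configuration on the same bundle. We will apply Proposition 4.4 to $U'$. Put
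$$h_i=Z-Z_p^i,\qquad h_i'=Z'-Z_0^i,\qquad\bar d_i=\max_{|x_j-x_i|\le4}d_j,$$
$$\mathfrak D=\sum_i\Big(d_i^2+\int_{\mathbb D_i}|u-u_p^i|^4\Big),\qquad\mathcal C'=\mathcal C(U').$$
Note that $\sum_i\bar d_i^2\le C\sum_id_i^2$. The field $Z_0-Z_p$ is $O(|p|)$ in $C^3$. So (3.5) gives, on $\mathbb D(x_i,3)$,
$$|h_i'-h_i|=|R-R^i|\le C|p|\min(1,\bar d_i),\qquad|\Sigma-\Sigma_p^i|\le C\min(1,\bar d_i). \tag{5.2}$$
In particular $\|U'-c_i\|_{L^4(\mathbb D(x_i,3))}\le C\bar d_i$.

**The constraint.** We have
$$\mathcal C'-\mathcal C(U)=(\mathcal D_AR_u-iR_Au',\ \operatorname{curl}R_A),$$
$$-\mathcal C(U_p^i)=(\mathcal D_{A_p^i}R_u^i-iR_A^iu_0^i,\ \operatorname{curl}R_A^i),$$
and
$$\mathcal D_AR_u=\sum_j\chi_j\big(\mathcal D_{A_p^j}R_u^j-i(A-A_p^j)R_u^j\big)+\sum_j\nabla\chi_j\,(R_u^j-R_u^i).$$
Expand $\operatorname{curl}R_A$ in the same way. Then (3.5) and (5.2) give
$$\|\mathcal C'-\mathcal C(U)+\mathcal C(U_p^i)\|_{L^2(\mathbb D_i)}\le C|p|\bar d_i . \tag{5.3}$$
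By (3.2), the components of $\mathcal C(U)-\mathcal C(U_p^i)$ differ from the two expressions squared in $\mathcal P$ by
$$\epsilon(\sigma-\sigma_p^i)\qquad\text{and}\qquad2t\epsilon(m-m_p^i)-t(|u|^2-|u_p^i|^2).$$
Hence, also when $t=0$,
$$\|\mathcal C'\|_2^2\le C|p|\,\mathcal P+C|p|^2\,\mathfrak D . \tag{5.4}$$

**The distance.** Let $\tilde c$ attain $d_i'=d_0(U';x_i,3)$. Then $\|\tilde c-c_i\|_{L^4(\mathbb D(x_i,3))}\le C\bar d_i$. Testing $d_i$ with $U_p^{\tilde c}$, and using (3.5) and (5.2), gives
$$d_i\le d_i'+C|p|\bar d_i .$$
For small $p$ this implies $\sum_id_i^2\le C\sum_i d_i'^2$.

Let $f'=\omega*|u'|^4$. If $\int_{\mathbb D_i}|u-u_p^i|^4$ exceeds a suitable constant, it is at most $C\int_{\mathbb D_i}(f'-8)_+$. Otherwise it is at most $Cd_i^2$. Therefore
$$\mathfrak D\le C\int_{\mathbb T}\big(d_0(U';y,4)^2+(f'-8)_+\big)\,dy .$$
Proposition 4.4, in which now $\eta^2\le C\mathfrak D$, and Young's inequality give
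$$\int_{\mathbb T}\big(L_0(Z')-\bar e_0\big)\ge C^{-1}\mathfrak D-C\|\mathcal C'\|_2^2 . \tag{5.5}$$

### 5.3 Cancellation of the linear terms

**Lemma 5.2.** *We have*
$$\Big|\int_{\mathbb T}\big(L_p(Z)-\bar e_p\big)-\int_{\mathbb T}\big(L_0(Z')-\bar e_0\big)\Big|\le C|p|\big(\mathfrak D+\|\mathcal C'\|_2^2\big).$$

*Proof.* Apply (5.1) to both Lagrangians. On $\mathbb D_i$, the difference of the integrands is
$$\operatorname{div}X_i+\mathcal R_p(Z_p^i,h_i)-\mathcal R_0(Z_0^i,h_i'),$$
where
$$X_i=Y_p^i+\alpha(Z_p^i,h_i)-Y_0^i-\alpha(Z_0^i,h_i').$$

*Step 1: the remainders.* By (5.2) and (5.3), the first terms of $\mathcal R_p$ and $\mathcal R_0$ differ in $L^1(\mathbb D_i)$ by at most $C|p|\bar d_i\big(\bar d_i+\|\mathcal C'\|_{L^2(\mathbb D_i)}\big)$. The second terms differ by at most $C|p|\bar d_i^2$.

The other terms are polynomials in $(h_u,h_\Sigma)$, of degrees between two and four, whose coefficients differ by $O(|p|)$. By (5.2), their difference is pointwise at most
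$$C|p|\big(\bar d_i^2+|u-u_p^i|^2+|u-u_p^i|^4\big).$$
All of these sum to an acceptable error. Since $\sum_j\nabla\chi_j=0$, it remains to estimate
$$\sum_j\int\chi_j\operatorname{div}X_j=-\sum_{i,j}\int\chi_i\nabla\chi_j\cdot(X_j-X_i). \tag{5.6}$$

*Step 2: $X_j-X_i$ is nearly a curl.* If $\mathbb D_i$ meets $\mathbb D_j$, use Lemma 3.3 on $\mathbb D_i$ to write $c_j=[\xi_{ij},\lambda_{ij}]c_i$. By the bilinearity of $\alpha$, $X_j-X_i$ equals
$$\big[Y_p^j-Y_p^i-\alpha(Z_p^i,Z_p^j-Z_p^i)\big]+\alpha(Z_p^j-Z_p^i,h_j)$$
minus the same expression with $p$ replaced by $0$ and $h_j$ by $h_j'$.

The two terms outside the brackets differ by
$$\alpha(R^i-R^j,h_j)+\alpha(Z_0^j-Z_0^i,h_j-h_j'),$$
which is $O(|p|\bar d_i^2)$ in $L^1(\mathbb D_i\cap\mathbb D_j)$.

In the brackets, replace each difference by its linearization with $\mathfrak t=(\xi_{ij},\lambda_{ij})$. Write $\mathsf E(Y)=Y^j-Y^i-\mathfrak tY^i$ for the error. The errors of the two brackets differ by
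$$\mathsf E(Y_p-Y_0)+\alpha\big(R^i,\mathsf E(Z_p)\big)+\alpha\big(Z_0^i,\mathsf E(Z_0-Z_p)\big).$$
By Lemma 3.3 this is $O(|p|\bar d_i^2)$. Lemma 5.1 now gives
$$X_j-X_i=\nabla^\perp S_{ij}+O_{L^1}(|p|\bar d_i^2),$$
where
$$S_{ij}=2(m_p-m_0)^i\lambda_{ij}+(\mathbf s_p-\mathbf s_0)^i\cdot\xi_{ij}+(s_p-s_0)^i\operatorname{curl}\xi_{ij}.$$

*Step 3: $S_{ij}$ is nearly a cocycle.* We claim that on $\mathbb D_i\cap\mathbb D_j\cap\mathbb D_k$,
$$S_{ki}+S_{ij}-S_{kj}=O(|p|\bar d_k^2). \tag{5.7}$$
Each term is $O(|p|\bar d_k)$. So the claim holds whenever $\bar d_k$ is at least a fixed constant, and in particular at defects.

Suppose then that $\bar d_k$ is small. The stabilizer is discrete, so the small motions relating the three crystals are unique, and $g_{kj}=g_{ki}\circ g_{ij}$. Hence $\xi_{kj}=\xi_{ki}+\xi_{ij}+O(\bar d_k^2)$ in $C^1$.

By Stokes' theorem, $|\lambda_{ki}+\lambda_{ij}-\lambda_{kj}|(x)$ is the flux through the triangle with vertices $x$, $g_{ki}x$ and $g_{kj}x$. This is also $O(\bar d_k^2)$. Finally, the coefficients in $S_{ij}$ are $O(|p|)$, and by (3.5) they change by $O(|p|\bar d_k)$ when the superscript $i$ is replaced by $k$. This proves (5.7).

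*Step 4: summation.* Integrating by parts, (5.6) equals
$$\sum_{i,j}\int S_{ij}\,\nabla^\perp\chi_i\cdot\nabla\chi_j+O(|p|\mathfrak D).$$
Insert $1=\sum_k\chi_k$ and use (5.7) to replace $S_{ij}$ by $S_{kj}-S_{ki}$. The error is $O(|p|\mathfrak D)$. The resulting sums vanish pointwise, because $\sum_i\nabla\chi_i=0$. ∎

### 5.4 Conclusion

Combining (3.1), Lemma 5.2, (5.5) and (5.4), we obtain
$$E_p(U)-\bar e_p|\mathbb T|\ \ge\ \mathcal P+(C^{-1}-C|p|)\mathfrak D-C\|\mathcal C'\|_2^2\ \ge\ \tfrac12\mathcal P+\tfrac1{2C}\mathfrak D$$
for $|p|$ below an absolute constant. Since $\int_{\mathbb T}d_p(U;y,1)^2\,dy\le C\sum_id_i^2$, this proves the inequality in Theorem 3.2.

If $E_p(U)=\bar e_p|\mathbb T|$, then every $d_i$ vanishes. By Lemma 3.3, all the $c_i$ and their lifts are gauge transforms of a single crystal. Their gauge factors agree on overlaps, since $u\ne0$ almost everywhere. They patch to one gauge transformation of the plane, so $U$ is a copy of $U_p$. ∎

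## 6. Proofs of the main results

**Proof of Theorem 1.** For small $\epsilon>0$ set
$$t=\frac\epsilon{2\kappa^2-1},\qquad\ell^2=\frac{2\pi+t\mu+\beta\epsilon}{\kappa^2},\qquad H=\frac{2\pi+t\mu}{\ell^2},$$
where $\mu=\mu(p)=1+O(|p|)$. Then
$$\frac{\kappa^2}H-1=\frac{\beta\epsilon}{2\pi+t\mu}.$$
Let $\epsilon$ range over $\big(0,\eta_1\min(1,2\kappa^2-1)\big]$. By continuity, $H$ covers the interval in Theorem 1, provided $\eta_0$ is small enough.

Define $(u,A')$ by
$$\psi(\ell x)=\ell^{-1}\sqrt{2t}\,u(x),\qquad A(\ell x)=\ell^{-1}A'(x).$$
On a torus we have Bogomolny's identity $\int|\nabla_A\psi|^2=\int|\mathcal D_A\psi|^2+B|\psi|^2$. Completing the square in $B$ gives
$$\mathcal G_{\mathbb T}(\psi,A)=\frac{\kappa^2}2|\mathbb T|+\frac{2t\epsilon}{\ell^2}\,E_p(u,A'),$$
where $E_p$ is taken on $\ell^{-1}\mathbb T$. Theorem 3.2 now gives the result, with $U_\triangle$ the rescaled $U_p$. Since $u_p$ is symmetric and $C^1$-close to $\theta$, its zeros are exactly the lattice points. ∎

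**Proof of Theorem 2.** Take $t=0$. The equation $2\pi G\varrho=\epsilon\langle|u_p|^2\rangle$ determines $\epsilon$ as an analytic function of small $G\varrho$. Put $\psi(\sqrt\pi x)=(\epsilon/2\pi G)^{1/2}u(x)$ and $A'(x)=\sqrt\pi A(\sqrt\pi x)$. Under the mass constraint, the energy per unit area is
$$\varrho+\frac{\epsilon^2}{4\pi^2G}\Big(\frac{E_p(u,A')}{|\pi^{-1/2}\mathbb T|}+\beta\langle|u_p|^2\rangle\Big),$$
and Theorem 3.2 applies.

By [14, Theorem 3.1], $e^{\rm GP}(\varrho)$ is the common thermodynamic limit of the Dirichlet and Neumann problems. A Dirichlet state on a square of area in $\pi\mathbb N$ is a configuration on a torus, which gives the lower bound. Restricting the lattice solution to a square and normalizing its mass gives the upper bound. Analyticity follows from Lemma 3.1. ∎

**Proof of Corollary 3.** For (1), place the perturbation in a large torus whose periods are periods of $U_\triangle$, and apply Theorem 1.

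For (2), the lattice solution gives the upper bound $e_\triangle|L\Omega|+O(L)$. Let $U$ be a minimizer; it satisfies $|\psi|\le1$. Place $L\Omega$ in a large torus as in (1), with $U$ inside $L\Omega$ and $U_\triangle$ outside.

Multiply both sections by a cutoff $\cos\vartheta$ that vanishes within distance one of $\partial(L\Omega)$ and equals one beyond distance two. This costs $O(L)$, because
$$|\nabla_A(\cos\vartheta\,\psi)|^2\le|\nabla_A\psi|^2+|\nabla\vartheta|^2|\psi|^2 .$$
In the outer half of the collar where the sections vanish, add a bounded bump to the magnetic field. Choose its flux in $[0,2\pi)$ so that the total flux lies in $2\pi\mathbb Z$. The two connections then patch to a connection on a line bundle over the torus. By (1.1),
$$\mathcal G_{L\Omega}(U)\ge e_\triangle|L\Omega|+\frac1{C(\kappa,H)}\int\operatorname{dist}_y(U)^2\,dy-O(L),$$
where $y$ ranges over the points of $L\Omega$ at distance more than $2+\ell$ from the boundary. This proves (2).

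For (3), apply Theorem 1 to almost every horizontal slice. The remaining terms of the energy density are $|(\partial_3-iA_3)\psi|^2$ and the square of the horizontal magnetic field. They are nonnegative, and they vanish only if the configuration is independent of $x_3$ up to gauge. ∎
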